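\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{subl}[theorem]{Sublemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\operatorname{\mathsf P}}
\newcommand{\E}{\operatorname{\mathsf E}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\vp}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{An exact Gaussian bound on the Rademacher tails\\ in dimensions five and higher}
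\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For isotropic Rademacher sums in $\R^d$ with $d\ge5$, the tail of the Euclidean norm is shown to be at most the corresponding Gaussian tail, with no extra factor, as soon as the latter is below an absolute constant. For $d\le4$ this inequality fails at every level but holds asymptotically. This gives the multivariate form of Efron's conjecture in all dimensions. It follows that, under orthant symmetry alone, the $\chi^2$ version of Hotelling's test is conservative at small levels for all sample sizes if and only if $d\ge5$.
\end{abstract}

\tableofcontents

\section{Introduction, summary, and discussion}\label{intro}

Throughout, $\vp_1,\vp_2,\dots$ are independent Rademacher random variables (r.v.'s), each equal to $1$ or $-1$ with probability $\frac12$. Take any vectors $v_1,\dots,v_n\in\R^d$ with
\begin{equation}\label{eq:norm}
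v_1v_1^{\mathsf T}+\dots+v_nv_n^{\mathsf T}=I_d,
\end{equation}
and put
\[
S_n:=\vp_1v_1+\dots+\vp_nv_n .
\]
Thus $|S_n|^2=\vp^{\mathsf T}\Pi\vp$, where $\Pi=(\ip{v_j}{v_k})$ is an arbitrary orthoprojector of rank $d$ in $\R^n$. Write $Z$ for a standard normal vector in $\R^d$, and let $\chi_d^2:=|Z|^2$.

The problem of comparing $\P(|S_n|^2\ge u)$ with $\P(\chi^2_d\ge u)$ comes from statistics. Efron \cite{efron} for $d=1$, and Eaton and Efron \cite{eaton-efron} for general $d$, showed that it governs the behavior of the Student and Hotelling tests when the observations are only assumed to be symmetric. They also obtained moment comparisons suggesting that the Gaussian approximation is conservative. Following Eaton's work \cite{eaton}, Pinelis \cite{pin94} proved that
\begin{equation}\label{eq:pin94}
\P(|S_n|^2\ge u)\le\tfrac{2e^3}9\,\P(\chi_d^2\ge u)
\end{equation}
for all $d$ and $u$; here $\frac{2e^3}9=4.46\dots$. A comparison with a constant factor for complex coefficients is given in \cite{CLT}.

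For $d=1$ much more is known. Bentkus and Dzindzalieta \cite{bent-dzin} found the best constant factor, $3.17\dots$. Pinelis \cite{pin12} confirmed Efron's conjecture that the factor may be taken to tend to $1$, by proving that
\begin{equation}\label{eq:pin12}
\P(S_n\ge x)\le\Big(1+\frac{14.11}x\Big)\P(Z\ge x)\qquad(d=1,\ x>0).
\end{equation}
The exact supremum of the left-hand side appears to be a complicated function of $x$; in particular, it is not always given by equal coefficients \cite{pin15}.

The question behind these results is whether the Gaussian tail itself is a valid bound. The answer turns out to depend on the dimension. Let
\[
\beta:=|v_1|^4+\dots+|v_n|^4 .
\]

\begin{theorem}\label{th:}
There are absolute constants $t_0>0$ and $c>0$ such that, whenever $d\ge5$ and $u\ge d+t_0\sqrt d$,
\begin{equation}\label{eq:}
\P(|S_n|^2\ge u)\le\P(\chi_d^2\ge u)
\end{equation}
for all $n$ and all $v_1,\dots,v_n$ satisfying \eqref{eq:norm}. More precisely, the ratio of the two sides of \eqref{eq:} is at most $1-c\min\{1,\beta(u/d-1)^2\}$.
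\end{theorem}

The number $5$ cannot be lowered.

\begin{theorem}\label{th:low}
Let $d\le4$ and $u>0$.
\begin{enumerate}
\item[(I)] With an absolute constant $C$, one always has
\[
\P(|S_n|^2\ge u)\le\Big(1+\frac C{\sqrt u}\Big)\P(\chi_d^2\ge u).
\]
\item[(II)] There exist $n$ and $v_1,\dots,v_n$ satisfying \eqref{eq:norm} for which
\[
\P(|S_n|^2\ge u)>\P(\chi_d^2\ge u).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:best}
By the central limit theorem, the bound \eqref{eq:} is the best possible for each $d$ and $u$ in its range. So Theorem~\ref{th:} gives the exact supremum of $\P(|S_n|^2\ge u)$ there, and shows that it is not attained. Some restriction on $u$ is needed, because $|S_n|^2\equiv d$ when $n=d$. The constant $t_0$ does not depend on $d$, but its numerical value has not been computed. In particular, nothing is claimed here about a specific level such as $0.05$.
\end{remark}

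Let us turn to Hotelling's test. Suppose that random vectors $X_1,\dots,X_n$ in $\R^d$ are orthant symmetric, that is, their joint law does not change when any of them are multiplied by $-1$. This is so if they are independent and symmetric; no moments and no identity of distributions are needed. Let $\Pi$ be the orthoprojector onto the column space of the $n\times d$ data matrix, and let $R^2:=\mathbf 1^{\mathsf T}\Pi\mathbf 1$. When the sample covariance matrix is nonsingular, Hotelling's statistic is $T^2=(n-1)R^2/(n-R^2)$. Let $q_{d,\alpha}$ be defined by $\P(\chi_d^2\ge q_{d,\alpha})=\alpha$.

\begin{corollary}\label{cor:}
There is an absolute constant $\alpha_0>0$ such that
\begin{equation}\label{eq:hot}
\P(R^2\ge q_{d,\alpha})\le\alpha
\end{equation}
for all $d\ge5$, all $\alpha\in(0,\alpha_0]$, all $n$, and all orthant symmetric samples. If $d\le4$, then for every $\alpha\in(0,1)$ inequality \eqref{eq:hot} fails for some independent symmetric sample.
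\end{corollary}

Indeed, as in \cite{eaton-efron}, $R^2$ is distributed as $\vp^{\mathsf T}\Pi\vp$ with $\vp$ independent of $\Pi$. Condition on $\Pi$, and let $r\le d$ be its rank. For each $t>0$ one has $\inf_d\P(\chi_d^2\ge d+t\sqrt d\,)>0$. Hence $u:=q_{d,\alpha}\ge d+t\sqrt d$ for all $d$ once $\alpha$ is small enough. If $r\ge5$, apply Theorem~\ref{th:} in dimension $r$. If $r\le4$, apply part (I) of Theorem~\ref{th:low} and note that $(1+C/\sqrt u\,)\P(\chi^2_4\ge u)\le\P(\chi^2_5\ge u)$ for large $u$. For the last assertion, take $X_j=\vp_jv_j$ in part (II).

Theorem~\ref{th:} also covers $|\mathcal Ey|^2$, where $\mathcal E$ is a matrix of independent signs with $d$ rows and $y$ is a unit vector. Thus, in the stated range, the upper tail for the $\pm1$ random projections of Achlioptas \cite{achl} is at most that for Gaussian projections.

The role of the dimension can be explained as follows. The negative kurtosis of the $\vp_j$'s lowers the tail by an amount proportional to $\beta$, with a coefficient that grows with $u$. The discreteness of $S_n$ may raise the tail, by as much as the error in counting lattice points in a ball. That error is of the order $\beta$ if $d\ge5$ and can be of a larger order if $d\le4$.

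The closest earlier results on this second effect are limit theorems. Bentkus and G\"otze \cite{BG96,BG97} obtained the rate $1/n$ in the central limit theorem for quadratic forms in sufficiently high dimensions. G\"otze \cite{gotze04} solved the lattice point problem for ellipsoids with $d\ge5$, and G\"otze and Zaitsev \cite{GZ} obtained the rate $1/n$ for $d\ge5$ and identically distributed summands. The scheme of Section~\ref{decay} (symmetrization, reduction to a theta series, and averaging over lattices) comes from those papers, and its last step uses a theorem of G\"otze and Margulis \cite{BGHM}. Those results bound the absolute error and do not give its sign. For \eqref{eq:} one needs the sign. One also needs relative errors that are uniform in $d$, in the $v_j$'s, and in $u$, however far in the tail. As in \cite{pin12}, we tilt with the parameter that is optimal for the Gaussian law.

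\section{Proof of Theorem~\ref{th:}: outline}\label{outline}

This section states six lemmas and deduces from them Theorem~\ref{th:} and part (I) of Theorem~\ref{th:low}. Five of the lemmas are proved in Section~\ref{lemmas}. Lemma~\ref{lem:decay} takes more work and is proved in Section~\ref{decay}, by means of two sublemmas. Part (II) of Theorem~\ref{th:low} is proved in Section~\ref{low}.

The letters $c$ and $C$ denote positive absolute constants, which may change from one occurrence to another. Symbols introduced inside a proof are local to it. The inner product is extended bilinearly to $\C^d$.

Assume that $d\ge2$, that all $v_j\ne0$, and that $u=d+t\sqrt d$ with $t\ge1$. Put
\[
p:=\P(\chi_d^2\ge u),\qquad \la:=\frac ud,\qquad \theta:=\frac12\Big(1-\frac1\la\Big),
\]
\[
N:=\frac d\beta,\qquad \Ga:=\frac{t^2}N=\beta(\la-1)^2 .
\]
Since $|v_j|\le1$ and $\sum_j|v_j|^2=d$, we have $N\ge1$. One may think of $N$ as the effective number of summands per dimension. Note also that $2\theta u=u-d$ and $2\theta\la\sqrt d=t$.

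We shall always write $z:=\theta+i\tau$ with real $\tau$. Let
\[
M(z):=\E e^{z|S_n|^2},\qquad M_0(z):=\E e^{z|Z|^2}=(1-2z)^{-d/2},
\]
so that $M_0(\theta)=\la^{d/2}$. For $0<a\le b$ let
\[
J(a,b):=\la^{-d/2}\int_a^b|M(z)-M_0(z)|\,\frac{d\tau}\tau,
\]
and let $J(a,b):=0$ if $a>b$. With $U:=Z/|Z|$, introduce the entire function
\[
\Psi(\zeta):=\E\prod_j\Big[\ch\big(\sqrt\zeta\,\ip{v_j}U\big)\,e^{-\zeta\ip{v_j}U^2/2}\Big].
\]
It measures the gain due to the kurtosis.

\begin{lemma}\label{lem:gain}
The function $\Psi$ is positive and decreasing on $[0,\infty)$, and
\[
\Psi(u-d)\le1-c\min(1,\Ga),\qquad \Psi\big(\tfrac{u-d}2\big)\le C\,\Ga^{-1/8}.
\]
\end{lemma}

\begin{lemma}\label{lem:smooth}
For every $L\ge\theta/4$,
\begin{equation}\label{eq:smooth}
\frac{\P(|S_n|^2\ge u)}p\le\Psi(u-d)+C\Big(\frac\theta L+\frac\Ga t+t\,J(\theta/4,L)\Big).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:big}
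There is an absolute constant $K\ge1$ such that $\P(|S_n|^2\ge u)\le p/2$ whenever $\Ga\ge K$.
\end{lemma}

Fix this $K$. In the remaining three lemmas it is assumed that
\begin{equation}\label{eq:regime}
\Ga\le K\text{ and $t$ exceeds a large enough absolute constant.}
\end{equation}
Then $N\ge t^2/K$ is large as well, and $\la\le1+t\le C\sqrt N$. Let $\eta:=10^{-5}$.

\begin{lemma}\label{lem:decay}
Let $s\in\{5,100\}$ and $d\ge s$. Let $W=\sum_j\xi_jw_j$ be a finite sum, where the $\xi_j$'s are independent, each of them is Rademacher or standard normal, and the vectors $w_j\in\R^d$ satisfy
\begin{equation}\label{eq:w}
\sum_jw_jw_j^{\mathsf T}\le I_d,\qquad\sum_j|w_j|^2\ge(1-\eta)d,\qquad\sum_j|w_j|^4\le\frac dN .
\end{equation}
Then for all $a\in\C^d$ and $0<\tau\le\sqrt{N/d}$,
\begin{equation}\label{eq:decay1}
\big|\E e^{z|W|^2+\ip aW}\big|\le C\la^{d/2}e^{\la|\re a|^2}(\tau\sqrt d\,)^{-s/2}.
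\end{equation}
Moreover,
\begin{equation}\label{eq:decay2}
\int_{\sqrt{N/d}}^{N/\sqrt d}\big|\E e^{z|W|^2}\big|\,\frac{d\tau}\tau\le\frac{C\la^{d/2}}N .
\end{equation}
\end{lemma}

This is the only one of the lemmas that needs $d\ge5$. It applies both to $S_n$ and to $Z$. The intermediate frequencies are treated in two ways, according to the size of $t$ relative to $d$.

\begin{lemma}\label{lem:far}
If $t\ge d^{10}$, then $J(\theta/4,\tau_1)\le C/N$, where
\[
\tau_1:=\frac1{\ln N}\sqrt{\frac N{ud}} .
\]
\end{lemma}

\begin{lemma}\label{lem:near}
If $t<d^{10}$, then $J\big(\theta/4,\sqrt{N/d}\,\big)\le C/N$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:}]
By Lemma~\ref{lem:big}, we may assume \eqref{eq:regime}. Take $L:=N/\sqrt d$. Then $\theta/L=t/(2\la N)\le\Ga/t$. We claim that
\begin{equation}\label{eq:J}
J(\theta/4,L)\le Ct^{0.9}/N .
\end{equation}
By \eqref{eq:decay2}, $J(\sqrt{N/d},L)\le C/N$. So, for $t<d^{10}$ the claim follows from Lemma~\ref{lem:near}. For $t\ge d^{10}$ we have $u\le2t^{21/20}$, and \eqref{eq:decay1} with $s=5$ gives
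\[
J\big(\tau_1,\sqrt{N/d}\,\big)\le C\Big(\frac{u\ln^2N}N\Big)^{5/4}\le\frac{Ct^{21/16}}{N^{1.24}}\le\frac{Ct^{0.9}}N,
\]
because $N\ge t^2/K$. Together with Lemma~\ref{lem:far}, this proves \eqref{eq:J}.

Lemmas~\ref{lem:gain} and \ref{lem:smooth} now yield
\[
\P(|S_n|^2\ge u)/p\le1-c\,\Ga+C\,\Ga\,t^{-0.1}.
\]
For large $t$ the right-hand side is at most $1-c\,\Ga/2$.
\end{proof}

\begin{proof}[Proof of part (I) of Theorem~\ref{th:low}]
The case $d=1$ follows from \eqref{eq:pin12}, and the assertion is trivial for bounded $u$. So let $2\le d\le4$. In view of Lemma~\ref{lem:big}, assume \eqref{eq:regime}; here $t\ge d^{10}$ and $ct\le u\le Ct$. Using Lemmas~\ref{lem:gain}, \ref{lem:far}, and \ref{lem:smooth} with $L=\tau_1$, we get
\[
\P(|S_n|^2\ge u)/p\le1-c\,\Ga+C\sqrt{t/N}\,\ln N .
\]
If $N\le t^4$, the last term is at most $C\sqrt{\Ga/t}\,\ln t\le c\,\Ga+Ct^{-1}\ln^2t$. If $N>t^4$, it is at most $Ct^{-3/2}\ln t$. In both cases the ratio is at most $1+Cu^{-1}\ln^2u$, which is more than was claimed.
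\end{proof}

\section{Proofs of Lemmas~\ref{lem:gain}, \ref{lem:smooth}, \ref{lem:big}, \ref{lem:far}, and \ref{lem:near}}\label{lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
The function $\ell(h):=h^2/2-\ln\ch h$ increases in $|h|$, and $\ell(h)\ge c\min(h^4,h^2)$. For $\zeta\ge0$ we have $\Psi(\zeta)=\E\exp\{-\sum_j\ell(h_j)\}$, where $h_j:=\sqrt\zeta\,\ip{v_j}U$. This gives the monotonicity. With $H:=\sum_jh_j^4$ we also have $\sum_j\min(h_j^4,h_j^2)\ge\frac12\min(H,\sqrt H)$. Hence
\begin{equation}\label{eq:Psi<}
\Psi(\zeta)\le\E\exp\{-c\min(H,\sqrt H)\}.
\end{equation}
Let $q(y):=\sum_j\ip{v_j}y^4$. Then
\begin{equation}\label{eq:Eq}
\E q(U)=\frac{3\beta}{d(d+2)},
\end{equation}
so that $\E H\ge c\,\Ga$ for $\zeta\ge(u-d)/2$.

By the Carbery--Wright inequality \cite{CW}, every nonzero polynomial $q$ of degree at most $4$ on $\R^d$ satisfies $\P(|q(Z)|\le\delta\E|q(Z)|)\le C\delta^{1/4}$ for all $\delta>0$. In our case $q(Z)=|Z|^4q(U)$, the two factors are independent, and $\P(|Z|^4\le2\E|Z|^4)\ge\frac12$. It follows that $\P(H\le\delta\,\Ga)\le C\delta^{1/4}$ for $\zeta\ge(u-d)/2$. Use this in \eqref{eq:Psi<}, first with a small constant $\delta$ and then with $\delta=\Ga^{-1/2}$.
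\end{proof}

Since $e^{z|y|^2}=\E e^{\sqrt{2z}\ip Zy}$ and $\sum_j\ip{v_j}Z^2=|Z|^2$, we have
\[
M(z)=\E\prod_j\ch\big(\sqrt{2z}\,\ip{v_j}Z\big)=\E e^{z|Z|^2}\Psi(2z|Z|^2).
\]
We compare this with
\[
M_*(z):=\E e^{z|Z|^2}\Psi(2\theta|Z|^2),
\]
which is the transform of a positive measure dominated by the law of $\chi_d^2$.

\begin{subl}\label{subl:sector}
Let $k:=k(\tau):=1+c\la^2\tau^2$ with a small enough $c$. Then
\begin{align*}
|M_*(z)-M_0(z)|&\le C\la^{d/2}k^{-d/4}\,\Ga/k&&\text{for }\tau\ge0,\\
|M(z)-M_*(z)|&\le C\la^{d/2}k^{-d/4}\,\frac\tau\theta\,\min(1,\Ga/k)&&\text{for }0\le\tau\le\theta/4 .
\end{align*}
\end{subl}

\begin{proof}
By the product formula for $\ch$,
\[
e^{-h^2/2}\ch h=\prod_{l\ge1}(1+w_l)e^{-w_l},\qquad w_l:=\frac{h^2}{\pi^2(l-\frac12)^2}.
\]
If $|\arg w|\le\pi/4$, then $|1+w|^2\le1+2\re w+2(\re w)^2\le e^{2\re w}$, and also $|(1+w)e^{-w}-1|\le|w|^2/2$. In view of \eqref{eq:Eq}, it follows that
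\begin{equation}\label{eq:sector}
|\Psi(\zeta)-1|\le\min\big(2,\,C|\zeta|^2\beta/d^2\big)\qquad\text{if }|\arg\zeta|\le\pi/4 .
\end{equation}
Both differences in the sublemma have the form $\E e^{z|Z|^2}F(|Z|^2)$. In the first, $F(r)=\Psi(2\theta r)-1$; in the second, $F(r)=\Psi(2zr)-\Psi(2\theta r)$. For $0\le\arg r\le\pi/8$, the first $F$ is bounded by $C\theta^2|r|^2\beta/d^2$. The second is bounded by $C\frac\tau\theta\min(1,\theta^2|r|^2\beta/d^2)$. This follows from \eqref{eq:sector} and Cauchy's estimate for $\Psi'$, because $\frac\pi8+\arctan\frac14<\frac\pi4$.

Now, in the integral of $r^{d/2-1}e^{-(1-2z)r/2}F(r)$ over $(0,\infty)$, rotate the ray of integration by the angle $\phi:=\min(\frac\pi8,\arctan2\la\tau)$. We have $\re[(1-2z)e^{i\phi}]=\varkappa/\la$, where $\varkappa:=\cos\phi+2\la\tau\sin\phi$ satisfies $\varkappa^2\ge k$. Thus
\[
\big|\E e^{z|Z|^2}F(|Z|^2)\big|\le(\la/\varkappa)^{d/2}\,\E\big|F(e^{i\phi}\la\chi_d^2/\varkappa)\big| .
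\]
It remains to note that $4\theta^2\la^2\beta=\Ga$ and $\E(\chi_d^2)^2\le2d^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\sigma:=\la\sqrt d$, $B:=\la^{d/2}e^{-\theta u}$, and $V:=\la\chi_d^2$. Then $2\theta\sigma=t$, and
\[
\E e^{\theta(\chi_d^2-u)}F(\chi_d^2)=B\E F(V)
\]
for bounded $F$. The density of $V$ is at most $C/\sigma$ everywhere and at least $c/\sigma$ on $[u,u+\sigma]$. So, with $b(y):=e^{-\theta y}\,\mathbf I\{y\ge0\}$,
\begin{equation}\label{eq:p}
p=B\E b(V-u)\ge cB/t .
\end{equation}

We need a majorant of $b$ with bounded spectrum. Write $\hat f(\tau):=\int f(y)e^{-i\tau y}dy$, so that $\hat b(\tau)=1/z$. Fix an even real Schwartz function $\kappa$ with $\hat\kappa=1$ on $[-\frac12,\frac12]$ and $\hat\kappa=0$ off $[-1,1]$, and let $\kappa_L(y):=L\kappa(Ly)$. The function $b-b*\kappa_L$ is bounded by $C$. Its Fourier transform is $(1-\hat\kappa(\tau/L))/z$, whose second derivative has $L^1$ norm at most $C/L^2$. Hence $|b-b*\kappa_L|(y)\le C/(1+L^2y^2)$. The function
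\[
\omega(y):=\frac{\sin^2(y/2)}{y^2}+\frac{\sin^2((y-1)/2)}{(y-1)^2}
\]
lies between two positive multiples of $1/(1+y^2)$ and has spectrum in $[-1,1]$. So, for a suitable $C$, the function $m(y):=(b*\kappa_L)(y)+C\omega(Ly)$ has spectrum in $[-L,L]$ and satisfies
\begin{equation}\label{eq:m}
0\le m(y)-b(y)\le\frac C{1+L^2y^2},\qquad|\hat m(\tau)|\le\frac C{|z|}.
\end{equation}
For the last bound we used that $|z|\le5L$ when $|\tau|\le L$.

Since $\mathbf I\{y\ge u\}\le e^{\theta(y-u)}m(y-u)$, Fourier inversion gives
\begin{equation}\label{eq:inv}
\begin{aligned}
\P(|S_n|^2\ge u)&\le\frac1{2\pi}\int_{-L}^L\hat m(\tau)e^{-zu}M(z)\,d\tau\\
&\le B\E m(V-u)\Psi(2\theta V)+Ce^{-\theta u}\int_0^L|M(z)-M_*(z)|\,\frac{d\tau}{|z|}.
\end{aligned}
\end{equation}
By the monotonicity of $\Psi$, \eqref{eq:m}, and \eqref{eq:p}, the first term on the right is at most
\[
p\,\Psi(u-d)+\frac{CB}{L\sigma}\le p\,\Psi(u-d)+\frac{Cp\,\theta}L .
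\]
In the second term, apply the second bound of Sublemma~\ref{subl:sector} on $[0,\theta/4]$. On $[\theta/4,L]$, use $|M-M_*|\le|M-M_0|+|M_*-M_0|$, the first bound of that sublemma, and the inequality $1/\tau\le16\tau/\theta^2$. This shows that the second term is at most
\[
CB\,J(\theta/4,L)+\frac{CB\,\Ga}{\theta^2}\int_0^\infty\tau k^{-d/4-1}d\tau .
\]
The last integral equals $C/\sigma^2$. Now \eqref{eq:smooth} follows from \eqref{eq:p} and $2\theta\sigma=t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:big}]
Since $t^2\ge\Ga$, both $t$ and $u$ are large when $\Ga$ is.

First let $d\ge5$, and use \eqref{eq:inv} with $L=\theta/4$. Split the expectation there according to whether $V\ge u/2$ or not. By \eqref{eq:m} and $\theta u\ge t/2$, the first term is at most
\[
CB\big[\Psi(\theta u)/t+(\theta u)^{-2}\big]\le Cp\,\big[\Psi(\tfrac{u-d}2)+1/t\big].
\]
By Sublemma~\ref{subl:sector}, the second term is at most
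\[
CB\theta^{-2}\int_0^\infty\tau k^{-d/4}d\tau\le CB/t^2\le Cp/t .
\]
It remains to use Lemma~\ref{lem:gain}.

Now let $2\le d\le4$, and put $x:=\sqrt u-1/\sqrt u$. If $|y|^2\ge u$, then $\P(\ip yU\ge x)\ge cu^{-(d-1)/2}$. Hence, with $U$ independent of $S_n$,
\[
\P(|S_n|^2\ge u)\le Cu^{(d-1)/2}\,\P(\ip{S_n}U\ge x).
\]
Condition on $U$. Let $h_j:=x\ip{v_j}U$ and $H:=\sum_j\ell(h_j)$, with $\ell$ as in the proof of Lemma~\ref{lem:gain}. Let $Y$ be the sum $\sum_jh_j\vp_j$ under the law tilted by $\exp\sum_jh_j\vp_j$. Then the conditional probability of the event $\ip{S_n}U\ge x$ is at most
\[
Ce^{-x^2/2-H}\sup_y\P(y\le Y\le y+1).
\]
We have $\sum_jh_j^2=x^2$, and the indices with $|h_j|>1$ contribute at most $CH$ to this sum. If $CH\le x^2/2$, then the Berry--Esseen inequality, applied to the remaining summands, bounds the supremum by $C/x$. Otherwise, $e^{-H/2}\le C/x$. In both cases the conditional probability is at most $Cx^{-1}e^{-u/2}e^{-H/2}$.

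Finally, $\E e^{-H/2}\le\Psi(x^2)^{1/2}\le\Psi(\frac{u-d}2)^{1/2}$ and $p\ge cu^{d/2-1}e^{-u/2}$. Thus $\P(|S_n|^2\ge u)\le Cp\,\Ga^{-1/16}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Here $\la\ge t^{19/20}$ is large and $\beta\le Kd/t^2$ is small. In particular, $\frac14\le\theta<\frac12$. Let $\theta/4\le\tau\le\tau_1$, so that $\tau\ge\frac1{16}$.

Start with the identity $e^{z|y|^2}=\pi^{-d/2}\int e^{z|y|^2-|y-g|^2}dg$. Its exponent equals
\[
z|g|^2+2z\ip g{y-g}-(1-z)|y-g|^2 .
\]
Represent $e^{-(1-z)|y-g|^2}$ by its Fourier integral, and take expectations with $y=S_n$ and with $y=Z$. Using the notation
\[
a:=2\theta g,\quad b:=2\tau g+\xi,\quad\mu:=a+ib,\quad\Delta(\mu):=\E e^{\ip\mu{S_n}}-\E e^{\ip\mu Z},
\]
we obtain
\begin{equation}\label{eq:window}
|M(z)-M_0(z)|\le C^d\tau^{-d/2}\iint e^{-\theta|g|^2-c|\xi|^2/\tau^2}\,|\Delta(\mu)|\,d\xi\,dg,
\end{equation}
the integration being over $\R^d\times\R^d$. Note that $|a|^2/2-\theta|g|^2=-\theta|g|^2/\la$.

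\emph{The region $\beta|\mu|^2\le\frac14$.} Let $h_j:=\ip{v_j}\mu$, so that $\Delta(\mu)=\prod_j\ch h_j-\prod_je^{h_j^2/2}$. For every complex $h$, both $|\ch h|$ and $|e^{h^2/2}|$ are at most $e^{(\re h)^2/2}$, and
\[
|\ch h-e^{h^2/2}|\le C|h|^4e^{(\re h)^2/2}.
\]
If $|h|\le1$, the first two bounds hold with the extra factor $e^{-c(\operatorname{Im}h)^2}$. The indices with $|v_j||\mu|>1$ contribute at most $\beta|\mu|^2\le\frac14$ to $\sum_j|v_j|^2$, and any single index contributes at most $\sqrt\beta\le\frac14$. So, replacing the factors one at a time, we get
\[
|\Delta(\mu)|\le C\beta|\mu|^4e^{|a|^2/2-c|b|^2}.
\]
Since $|g|^2\le C|b|^2+|\xi|^2/\tau^2$, the integrand in \eqref{eq:window} is at most $C\beta e^{-c|g|^2-c|b|^2}$ in this region. The change of variables $(g,\xi)\mapsto(g,b)$ has Jacobian $1$. Hence the region contributes at most $C^d\beta\tau^{-d/2}$ to \eqref{eq:window}.

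\emph{The region $\beta|\mu|^2>\frac14$.} Let $\rho^2:=|g|^2/\la+|\xi|^2/\tau^2$. Since $|\Delta(\mu)|\le2e^{|a|^2/2}$, the integrand is at most $2e^{-c\rho^2}$. Also, $|\mu|^2\le C\tau^2\la\rho^2$, whence
\[
\rho^2\ge\frac c{\beta\tau_1^2\la}=cd\ln^2N
\]
in this region. So its contribution is at most $C^d\la^{d/2}\tau^{d/2}e^{-cd\ln^2N}\le\la^{d/2}N^{-2}$.

Integrating in $\tau$, we find that
\[
J(\theta/4,\tau_1)\le C^d\la^{-d/2}\,d/N+CN^{-2}\ln N .
\]
This is at most $C/N$, because $\la$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Here $d>t^{1/10}$, so we may assume that $d\ge1/\eta$ and use Lemma~\ref{lem:decay} with $s=100$. Let $\theta/4\le\tau\le\sqrt{N/d}$ and $\omega:=\tau\sqrt d$. Then $|z|\le5\tau$ and
\[
\omega\ge\frac t{8\la}\ge\frac{\min(t,\sqrt d\,)}{16}\ge\frac{t^{1/20}}{16}\ge1 .
\]
It is enough to show that
\begin{equation}\label{eq:lind}
|M(z)-M_0(z)|\le C\la^{d/2}\,\Ga\,\omega^{-46}.
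\end{equation}
Indeed, \eqref{eq:lind} gives $J(\theta/4,\sqrt{N/d}\,)\le C\,\Ga t^{-46/20}\le C/N$.

If $\Ga\ge\frac1{400}$, then \eqref{eq:lind} follows by applying \eqref{eq:decay1} to $S_n$ and to $Z$. So let $\Ga<\frac1{400}$. We use Lindeberg's replacement method. Let $\gamma_1,\dots,\gamma_n$ be standard normal r.v.'s, independent of one another and of the $\vp_j$'s. Fix $j$, and put $v:=v_j$, $W:=\sum_{l<j}\vp_lv_l+\sum_{l>j}\gamma_lv_l$, and
\[
f_j(y):=e^{zy^2|v|^2}\,\E e^{z|W|^2+2zy\ip vW}.
\]
The function $f_j$ is entire, the sum $W$ satisfies \eqref{eq:w}, and
\[
M(z)-M_0(z)=\sum_j\E\big[f_j(\vp_j)-f_j(\gamma_j)\big].
\]
Let $r_j:=\big(|v|^2\la|z|(1+|z|)\big)^{-1/2}$. For real $y$ and complex $w$ with $|w|=r_j$,
\begin{align*}
\re\big[z(y+w)^2\big]|v|^2&\le\theta|v|^2y^2+2|y|+1,\\
\la\,\big|\re[2z(y+w)]\big|^2|v|^2&\le8\la\theta^2|v|^2y^2+8 .
\end{align*}
The two coefficients of $y^2$ add up to at most $5\la\theta\sqrt\beta=\frac52\sqrt\Ga\le\frac18$. So \eqref{eq:decay1} and Cauchy's estimate yield
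\[
|f_j^{(4)}(y)|\le Cr_j^{-4}e^{y^2/4}\la^{d/2}\omega^{-50}\qquad(y\in\R).
\]
The first three moments of $\vp_j$ and $\gamma_j$ coincide. Hence, by Taylor's formula, $|M(z)-M_0(z)|\le C\la^{d/2}\omega^{-50}\sum_jr_j^{-4}$. Finally,
\[
\sum_jr_j^{-4}=\beta\la^2|z|^2(1+|z|)^2\le C\la^2\omega^4/N\le C\,\Ga\,\omega^4 .
\]
This proves \eqref{eq:lind}.
\end{proof}

\section{Proof of Lemma~\ref{lem:decay}}\label{decay}

It suffices to consider Rademacher $\xi_j$'s. Indeed, a normal $\xi_j$ is the limit in distribution of normalized sums of Rademacher r.v.'s, and replacing it by such a sum preserves \eqref{eq:w}. One may pass to the limit because $\E e^{\theta'|W|^2}\le(1-2\theta')^{-d/2}$ for all $\theta'\in(0,\frac12)$.

For $g\in\R^d$, let $\E_g$ denote the expectation under the law tilted by $e^{\ip gW}$. Under this law the $\xi_j$'s are still independent. Put
\[
\phi_g(\tau):=\sup_{b\in\R^d}\big|\E_ge^{i\tau|W|^2+i\ip bW}\big| .
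\]
We shall bound $\phi_g$ by theta series in $s$ dimensions, however large $d$ is. Given positive constants $c_0$ and $C_0$, call a real $s\times s$ matrix $A$ \emph{admissible} if $\|A\|\le C_0$ and $|\det A|\ge1/C_0$, and let
\[
\Theta_A(r):=N^{-s/2}\sum_{m,l\in\Z^s}\exp\big\{-c_0|m|^2/N-c_0N|l-rAm|^2\big\}.
\]

\begin{subl}\label{subl:theta}
There are absolute constants $c_0$ and $C_0$ with the following property. For each $g$ with $|g|^2\le\eta^2Nd$ there is a random admissible matrix $A$ such that, for all $\tau>0$,
\[
\phi_g(\tau)\le C\E\Theta_A\big(\tau\sqrt d/N\big)^{1/2}.
\]
\end{subl}

\begin{subl}\label{subl:lattice}
For these $c_0,C_0$ and every admissible $A$,
\[
\Theta_A(r)^{1/2}\le C(Nr)^{-s/2}\quad\text{if }0<r\le N^{-1/2},\qquad
\int_{N^{-1/2}}^1\Theta_A(r)^{1/2}\,\frac{dr}r\le\frac CN .
\]
\end{subl}

Let us deduce the lemma. Take $g:=\sqrt{2\theta}\,Z+\re a$, with $Z$ independent of $W$. Since $e^{\theta|y|^2}=\E e^{\sqrt{2\theta}\ip Zy}$ and $\prod_j\ch\ip{w_j}g\le e^{|g|^2/2}$,
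\[
\big|\E e^{z|W|^2+\ip aW}\big|\le\E e^{|g|^2/2}\phi_g(\tau).
\]
Let $\delta:=1/(\la d)$. Then $1-2\theta(1+\delta)\ge(1-1/d)/\la$, and a Gaussian integration gives
\[
\E e^{(1+\delta)|g|^2/2}\le C\la^{d/2}e^{\la|\re a|^2}.
\]
On the event $|g|^2>\eta^2Nd$ we have $\delta|g|^2\ge cN/\la\ge c\sqrt N$. So this event contributes at most $C\la^{d/2}e^{\la|\re a|^2}e^{-c\sqrt N}$, which is negligible in both \eqref{eq:decay1} and \eqref{eq:decay2}. On its complement, apply the two sublemmas with $r=\tau\sqrt d/N$. This proves Lemma~\ref{lem:decay}, and we are left with the sublemmas.

\begin{proof}[Proof of Sublemma~\ref{subl:theta}]
\emph{Step 1: two groups of summands.} Discard the indices $j$ with $|w_j|^2>1/(\eta N)$. By \eqref{eq:w}, they contribute at most $\eta d$ to $\sum_j|w_j|^2$. Of the remaining indices, discard those with $|\ip{w_j}g|>1$. There are at most $|g|^2$ of these, so they also contribute at most $\eta d$.

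Split the rest into two groups $\mathcal J_1$ and $\mathcal J_2$. For $\nu=1,2$, let $\Sigma_\nu:=\sum_{j\in\mathcal J_\nu}w_jw_j^{\mathsf T}$ and $W_\nu:=\sum_{j\in\mathcal J_\nu}\xi_jw_j$. Averaging over a random splitting shows that one can have $\|\Sigma_1-\Sigma_2\|_{\rm HS}^2\le d/N\le\eta d$. Also,
\[
\|I_d-\Sigma_1-\Sigma_2\|_{\rm HS}^2\le\operatorname{tr}(I_d-\Sigma_1-\Sigma_2)\le3\eta d .
\]
Thus $\|2\Sigma_\nu-I_d\|^2_{\rm HS}\le8\eta d$, and $\Sigma_\nu$ has at most $32\eta d$ eigenvalues below $\frac14$. Consequently, there is an orthoprojector $P$ such that
\begin{equation}\label{eq:P}
\Sigma_1\ge P/4,\qquad\Sigma_2\ge P/4,\qquad d':=\operatorname{rank}P\ge0.999\,d .
\end{equation}
Since $d\ge s$ and $s\le100$, the integer $d'$ is at least $s$.

For the retained indices, $|\E_ge^{ih\xi_j}|^2=1-\sin^2h/\ch^2\ip{w_j}g\le1-\frac25\sin^2h$. Hence, for $y\in\R^d$,
\begin{equation}\label{eq:f}
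\big|\E_ge^{i\ip y{W_\nu}}\big|\le f_\nu(y):=\exp\Big\{-\frac1{10}\sum_{j\in\mathcal J_\nu}\big(1-\cos2\ip{w_j}y\big)\Big\}.
\end{equation}

\emph{Step 2: selection of $s$ directions in each group.} Let $X$ and $Y$ be independent symmetric compound Poisson vectors with the characteristic functions $f_1(\sqrt N\,\cdot)^{1/N}$ and $f_2(\sqrt N\,\cdot)^{1/N}$. Their covariance matrices are $\frac25\Sigma_1$ and $\frac25\Sigma_2$. The fourth cumulant of $\ip Xy$ is $\frac85N\sum_{j\in\mathcal J_1}\ip{w_j}y^4\le C|y|^4$, and similarly for $Y$. It follows that
\begin{equation}\label{eq:4th}
\E\ip XY^4\le C\E|Y|^4\le Cd^2 .
\end{equation}
Take independent copies $\mathbf X=(X_1,\dots,X_s)$ of $X$ and $\mathbf Y=(Y_1,\dots,Y_s)$ of $Y$, and let
\[
A:=\Big(\frac{\ip{X_j}{Y_k}}{\pi\sqrt d}\Big)_{j,k=1}^s .
\]
If $X$ has covariance matrix $\Sigma$, then $X_1\wedge\dots\wedge X_s$ has second moment matrix $s!\wedge^s\Sigma$. So, by \eqref{eq:P},
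\[
\E(\det A)^2\ge c\,d^{-s}\operatorname{tr}(\wedge^s\Sigma_1\,\wedge^s\Sigma_2)\ge c\,d^{-s}\binom{d'}s\ge c .
\]
Each term in the expansion of $\det A$ is a product of independent entries. So \eqref{eq:4th} gives $\E(\det A)^4\le C$, as well as $\E\|A\|^2\le C$. By the Paley--Zygmund and Markov inequalities, there are absolute constants $C_0$ and $c_1>0$ such that $A$ is admissible with probability at least $2c_1$.

Call $\mathbf Y$ good if $\P(A\text{ is admissible}\mid\mathbf Y)\ge c_1$. This event has probability at least $c_1$. Define a new law $\P^*$ as follows. First draw $\mathbf Y$ conditionally on its being good; then draw $\mathbf X$ conditionally on the admissibility of $A$. The law of $\mathbf Y$ and the conditional law of $\mathbf X$ under $\P^*$ have densities at most $1/c_1$ with respect to the original laws. Using also $\ln x\le x-1$, we get
\[
\ln f_2(y)\le-N\E\Big(1-\cos\frac{\ip Yy}{\sqrt N}\Big)\le-\frac{c_1N}s\E^*\sum_{k=1}^s\Big(1-\cos\frac{\ip{Y_k}y}{\sqrt N}\Big).
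\]
Thus, for a small absolute constant $c_2$,
\begin{equation}\label{eq:geom}
f_2(y)\le\exp\E^*\ln\vartheta_{\mathbf Y}(y),\qquad f_1(y)\le\exp\E^*\big[\ln\vartheta_{\mathbf X}(y)\mid\mathbf Y\big],
\end{equation}
where the second inequality is obtained in the same way as the first, and
\[
\vartheta_{\mathbf Y}(y):=\prod_{k=1}^s\sum_{l\in\Z}\exp\Big\{-c_2N\Big(l-\frac{\ip{Y_k}y}{2\pi\sqrt N}\Big)^2\Big\}.
\]
By Poisson summation,
\begin{equation}\label{eq:poisson}
\vartheta_{\mathbf Y}(y)=CN^{-s/2}\sum_{m\in\Z^s}e^{-\pi^2|m|^2/(c_2N)}\,e^{i\ip{Y(m)}y},\qquad Y(m):=\sum_k\frac{m_kY_k}{\sqrt N}.
\end{equation}

\emph{Step 3: symmetrization.} Condition on the discarded summands and apply the Cauchy--Schwarz inequality with respect to $W_2$. With $W_1'$ an independent copy of $W_1$, this and \eqref{eq:f} give
\[
\phi_g(\tau)^2\le\E_gf_2\big(2\tau(W_1-W_1')\big).
\]
We shall twice use H\"older's inequality in the form
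\[
\int\exp(\E^*\ln F)\,d\mu\le\exp\E^*\ln\int F\,d\mu
\]
for a positive random function $F$. By the first inequality in \eqref{eq:geom},
\[
\phi_g(\tau)^2\le\exp\E^*\ln\E_g\vartheta_{\mathbf Y}\big(2\tau(W_1-W_1')\big).
\]
By \eqref{eq:poisson} and \eqref{eq:f}, the inner expectation is at most
\[
CN^{-s/2}\sum_me^{-\pi^2|m|^2/(c_2N)}f_1\big(2\tau Y(m)\big).
\]
Now apply the second inequality in \eqref{eq:geom}, and H\"older's inequality to the sum over $m$. With $r:=\tau\sqrt d/N$ we have
\[
\vartheta_{\mathbf X}\big(2\tau Y(m)\big)=\sum_{l\in\Z^s}e^{-c_2N|l-rAm|^2}.
\]
So $\phi_g(\tau)^2\le C\exp\E^*\ln\Theta_A(r)$ for a suitable $c_0$. Taking square roots and using Jensen's inequality, we conclude that $\phi_g(\tau)\le C\E^*\Theta_A(r)^{1/2}$.
\end{proof}

The proof of the second sublemma needs some geometry of numbers. For a lattice $\La\subset\R^{2s}$, let $\alpha(\La)$ be the maximum of $1/\det\La'$ over all nonzero sublattices $\La'$ of $\La$, of all ranks. We shall only deal with lattices such that $c\le\det\La\le C$. The following facts about them are standard; see \cite{BGHM,GZ}.
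\begin{itemize}
\item For $R\ge1$, the ball of radius $R$ about $0$ contains at most $CR^{2s}\alpha(\La)$ points of $\La$.
\item If all nonzero vectors of $\La$ have length at least $c$, then $\alpha(\La)\le C$.
\item If $G$ is a linear map with $\|G\|\le C$ and $\|G^{-1}\|\le C$, then $\alpha(G\La)\le C\alpha(\La)$.
\end{itemize}
Let $SL_2(\R)$ act on $\R^s\times\R^s$ blockwise, and put
\[
D_a:=\begin{pmatrix}a&0\\0&1/a\end{pmatrix},\quad H_r:=\begin{pmatrix}1&-r\\0&1\end{pmatrix},\quad R_\psi:=\begin{pmatrix}\cos\psi&-\sin\psi\\ \sin\psi&\cos\psi\end{pmatrix}.
\]

\begin{proposition}[G\"otze and Margulis; see {\cite[Section~4]{BGHM}} and also \cite{GZ}]\label{prop:GM}
Let $\gamma s>2$. There is a constant $C(\gamma,s)$ such that, for every lattice $\La\subset\R^{2s}$ of determinant $1$ and every $a\ge1$,
\[
\int_0^{2\pi}\alpha(D_aR_\psi\La)^\gamma\,d\psi\le C(\gamma,s)\,a^{\gamma s-2}\alpha(\La)^\gamma .
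\]
\end{proposition}

\begin{proof}[Proof of Sublemma~\ref{subl:lattice}]
Let $\La:=\{(l,Am)\colon l,m\in\Z^s\}$. Since $A$ is admissible, $|Am|$ lies between two positive multiples of $|m|$. Hence
\begin{equation}\label{eq:Theta<}
\Theta_A(r)\le N^{-s/2}\sum_{w\in D_{\sqrt N}H_r\La}e^{-c|w|^2}\le CN^{-s/2}\alpha\big(D_{\sqrt N}H_r\La\big).
\end{equation}
For $0<r\le1$, consider the lattice
\[
\La_r:=D_{1/r}H_r\La=\{(l/r-Am,\ rAm)\colon l,m\in\Z^s\}.
\]
A nonzero vector of $\La_r$ with $l=0$ has length at least $|Am|\ge c$. If $l\ne0$, then $1\le r|l/r-Am|+|rAm|$, so the length is at least $\frac12$. Thus $\alpha(\La_r)\le C$.

Let $r\le N^{-1/2}$. We have $D_{\sqrt N}H_r\La=D_{r\sqrt N}\La_r$. For $a\le1$, the map $D_a$ multiplies the volume in any subspace by at least $a^s$. So $\alpha(D_{\sqrt N}H_r\La)\le C(r\sqrt N)^{-s}$, and the first assertion follows from \eqref{eq:Theta<}.

Now let $N^{-1/2}\le r\le1$, $a:=r\sqrt N\ge1$, and $0\le y\le1$. Then
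\[
D_{\sqrt N}H_{r+yr^2}\La=D_aH_y\La_r .
\]
Write $H_y=B_yR_{\arctan y}$, where $B_y$ is lower triangular and bounded. Since $a\ge1$, the matrices $D_aB_yD_a^{-1}$ and their inverses are bounded. Hence
\[
\alpha(D_aH_y\La_r)\le C\alpha(D_aR_{\arctan y}\La_r).
\]
Apply Proposition~\ref{prop:GM} to $\La_r$, rescaled to determinant $1$, with $\gamma=\frac12$. This is allowed because $s\ge5$. In view of \eqref{eq:Theta<}, we get
\[
\int_r^{r+r^2}\Theta_A(x)^{1/2}dx\le CN^{-s/4}\,r^2\,(r\sqrt N)^{s/2-2}=\frac CN\,r^{s/2}.
\]
Cover $[N^{-1/2},1]$ by consecutive intervals of the form $[r,r+r^2]$. Summing over them, we obtain
\[
\int_{N^{-1/2}}^1\Theta_A(x)^{1/2}\,\frac{dx}x\le\frac CN\int_0^2x^{s/2-3}dx\le\frac CN,
\]
again because $s\ge5$.
\end{proof}

\section{Proof of part (II) of Theorem~\ref{th:low}}\label{low}

For real $R>0$, let $\mathcal R_d(R)$ be the number of points $k\in\Z^d$ with $|k|^2\le R$, minus the volume of the ball $\{y\in\R^d\colon|y|^2\le R\}$. It is known that
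\begin{equation}\label{eq:Omega}
\liminf_{R\to\infty}R^{1-d/2}\,\mathcal R_d(R)=-\infty\qquad\text{for }d\le4 .
\end{equation}
For $d=1$ this is obvious. For $d=2,3,4$ it follows from the lower bounds $\Omega_-(R^{1/4})$, $\Omega_-(\sqrt{R\ln R}\,)$, and $\Omega_-(R\ln\ln R)$, which are due to Hardy, Szeg\H o, and Adhikari and P\'etermann \cite{AP}, respectively; see the survey \cite{IKKN}.

Fix $u>0$. The constants implied by $O(\cdot)$ below may depend on $u$. For large $R$, put
\[
m:=2\lfloor2R/u\rfloor,\qquad h:=2/\sqrt m,\qquad w:=h^2R .
\]
Then $u\le w\le u+O(h^2)$. Let $n:=md$, and let the list $v_1,\dots,v_n$ consist of $m$ copies of each of the vectors $e_1/\sqrt m,\dots,e_d/\sqrt m$, where $e_1,\dots,e_d$ is the standard basis. Since $m$ is even, $S_n$ takes its values in $h\Z^d$. Let $\varphi$ be the density of $Z$. By Stirling's formula,
\[
\P(S_n=hk)=h^d\varphi(hk)\big(1+O(h^2)\big)
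\]
uniformly over $k\in\Z^d$ with $|k|^2\le R$.

Let $\varphi_w$ be the value of $\varphi$ on the sphere $|y|^2=w$, and let $F:=\max(\varphi-\varphi_w,0)$. The function $F(y)+C|y|^2$ is convex. Hence $F(hk)$ exceeds the mean of $F$ over the cube with center $hk$ and side $h$ by at most $Ch^2$. Summing over the $O(h^{-d})$ points $k$ with $|k|^2\le R$, we find that
\begin{align*}
\P(|S_n|^2\le w)&\le\int F+\varphi_wh^d\,\#\{k\in\Z^d\colon|k|^2\le R\}+O(h^2)\\
&=\P(\chi_d^2\le w)+\varphi_wh^d\,\mathcal R_d(R)+O(h^2).
\end{align*}
Therefore,
\[
\P(|S_n|^2\ge u)-\P(\chi_d^2\ge u)\ge h^2\big[-\varphi_w\,w^{d/2-1}R^{1-d/2}\,\mathcal R_d(R)-O(1)\big].
\]
By \eqref{eq:Omega}, the right-hand side is positive for a suitable large $R$. \qed

\end{document}
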